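\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{theorem}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Degree thresholds for tiling hypergraphs with simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S_k$ be the complete $k$-uniform hypergraph on $k+1$ vertices, and let $\pi(S_k)$ be its Tur\'an density. For every sufficiently large $k$, we prove that the normalised minimum vertex degree needed to force a perfect $S_k$-tiling is exactly
\[1-\Big(\frac{k}{k+1}\Big)^{k-1}\big(1-\pi(S_k)\big).\]
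At $k=2$ this expression is the $2/3$ of the Corr\'adi--Hajnal theorem. Thus, in large uniformity, the tiling problem for simplices is equivalent to Tur\'an's problem. We also compare the thresholds for existence, covering and tiling: their distances from $1$ are asymptotic to $1/k$, $1/k$ and $1/(ek)$ respectively.
\end{abstract}

\section{Introduction}
\subsection{Notation}
A \emph{$k$-graph} is a $k$-uniform hypergraph. Its \emph{minimum degree} $\delta_1$ is the least number of edges through a vertex. The \emph{simplex} $S_k$ is the complete $k$-graph on $k+1$ vertices. A \emph{face} of a set or tuple is obtained by deleting one element. We put $x_+=\max(x,0)$ and $x_-=\max(-x,0)$, and we write $\E[X;A]$ for $\E[X\one_A]$. Throughout, $E_0,E_1,\ldots$ are independent exponential variables of mean $1$.

A \emph{Tur\'an system} is a $k$-graph in which every $(k+1)$-set of vertices has a face that is an edge. The least edge density of such a system on $n$ vertices is non-decreasing in $n$. Its limit is
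\[\tau_k=1-\pi(S_k)\ge \frac1{k+1}.\]
By permuting the vertices at random, we obtain on any finite set a \emph{random Tur\'an system} that contains each $k$-set with probability at most $\tau_k$.

\subsection{The problem}
Let $F$ be a $k$-graph. A $k$-graph $H$ has an \emph{$F$-covering} if each of its vertices lies in a copy of $F$. It has an \emph{$F$-factor}, or perfect $F$-tiling, if its vertex set can be partitioned into copies of $F$. Let $c_1(n,F)$ and $t_1(n,F)$ be the largest minimum degree of an $n$-vertex $k$-graph with no $F$-covering and with no $F$-factor, respectively. In the second case we assume that $|V(F)|$ divides $n$.

Finding one copy of $F$, covering by copies of $F$ and tiling by copies of $F$ are successively harder tasks. We want to know how their thresholds are related when $F$ is a simplex.

\subsection{Motivation and related work in extremal hypergraph theory}
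For triangles the picture is classical. The existence and covering thresholds are $n/2$, and the tiling threshold is $2n/3$ by the theorem of Corr\'adi and Hajnal~\cite{CH}. Hajnal and Szemer\'edi~\cite{HS} treated all complete graphs.

For hypergraphs, covering thresholds were introduced by Han, Zang and Zhao~\cite{HZZ}, who used them to determine $t_1(n,F)$ asymptotically for complete $3$-partite $3$-graphs. Falgas-Ravry and Zhao~\cite{FZ} began a systematic comparison of the three problems. They found the codegree covering threshold of the tetrahedron $S_3$ and asked about its vertex-degree analogue, which was then studied in~\cite{FMZ}. Lang~\cite{Lang} showed that asymptotic tiling thresholds are governed by space, divisibility and covering obstacles.

Tilings by complete hypergraphs have mostly been studied under codegree conditions. The case of $S_3$ was solved by Lo and Markstr\"om~\cite{LM} and by Keevash and Mycroft~\cite{KM}. For large cliques of fixed uniformity see~\cite{DHLP,Ind}. Under a vertex-degree condition there is a general sufficient bound of Lu and Sz\'ekely~\cite{LS}. To our knowledge, however, the vertex-degree threshold was not known for any complete $k$-graph with $k\ge3$ and more than one edge, even in terms of Tur\'an densities. A related line of work bounds the number of edges when a small linear number of disjoint copies is forbidden~\cite{HLLYZ}.

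Tur\'an densities cannot be avoided here, since a large $S_k$-free set obstructs tiling. Frankl and R\"odl~\cite{FR} proved $\tau_k=O(\log k/k)$. Pikhurko~\cite{Pik} proved
\begin{equation}\label{pik}
\tau_k=O(1/k),
\end{equation}
and the constant was improved in~\cite{GKPW}.

\subsection{Results}
Put
\[m_k=\Big(\frac{k}{k+1}\Big)^{k-1}\big(1-\pi(S_k)\big).\]

\begin{theorem}\label{main}
There is $k_0$ such that for every $k\ge k_0$, as $n\to\infty$ through multiples of $k+1$,
\[t_1(n,S_k)=(1-m_k+o(1))\binom{n-1}{k-1}.\]
\end{theorem}

This is an identity for each fixed $k\ge k_0$: there is no error term in $k$. Its proof needs the following estimate, which also locates the other two thresholds.

\begin{theorem}\label{turan}
As $k\to\infty$ we have $\tau_k=(1+o(1))/k$. For every fixed $k$ and $n\to\infty$,
\[1-\tau_k-o(1)\le c_1(n,S_k)\Big/\binom{n-1}{k-1}\le 1-\frac1{k+1}+o(1).\]
\end{theorem}

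The normalised thresholds therefore compare as follows.
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|c|}\hline
&existence&covering&tiling\\\hline
$S_2$&$\frac12$&$\frac12$&$\frac23$\\\hline
$S_k$, $k\to\infty$&$1-\frac{1+o(1)}k$&$1-\frac{1+o(1)}k$&$1-\frac{1+o(1)}{ek}$\\\hline
\end{tabular}
\end{center}

The factor $1/e$ is the constant in Feige's conjecture~\cite{Feige} on sums of non-negative random variables. Such inequalities were connected to fractional matchings by Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov~\cite{AFHRRS}. Feige's conjecture was recently deduced~\cite{Fu,NW} from a theorem of Vlassis and Thomas~\cite{VT} and Gr\"unbaum's inequality~\cite{Gr}. We use the same two ideas to prove a stability version for identically distributed variables. An exact analysis near the extremal distribution then gives Theorem~\ref{main}.

In Section~\ref{tiling} we prove Theorem~\ref{main}, assuming Theorem~\ref{turan} and the stability theorem. Section~\ref{exist}, which is independent of the rest, proves Theorem~\ref{turan}. Section~\ref{end} lists open problems, and the stability theorem is proved in the appendix.

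\section{The tiling threshold for $S_k$}\label{tiling}
\subsection{Lower bound}
In an extremal $S_k$-free $k$-graph on $N$ vertices, any two degrees differ by at most $\binom{N-2}{k-2}$. Otherwise we could gain edges by replacing one vertex with a twin of another. So such a $k$-graph has minimum degree $(\pi(S_k)-o(1))\binom{N-1}{k-1}$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{main}]
Place such a $k$-graph on a set $A$ of $kn/(k+1)+1$ vertices, and add all $k$-sets not contained in $A$. Every simplex uses one of the $n/(k+1)-1$ vertices outside $A$, so there is no $S_k$-factor. Each vertex lies in at most $(\tau_k+o(1))\binom{|A|-1}{k-1}=(m_k+o(1))\binom{n-1}{k-1}$ non-edges.
\end{proof}

\subsection{Upper bound}
The heart of the proof is the following weighted statement. For a probability space $\Omega$ and a symmetric measurable set $\G\subseteq\Omega^k$, let $d(x)$ be the probability that $(x,x_2,\ldots,x_k)\in\G$ when the $x_i$ are sampled independently.

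\begin{proposition}\label{weighted}
The following holds for all sufficiently large $k$. Let $\Omega$ be an atomless probability space. Let $w\colon\Omega\to\mathbb R$ be bounded and measurable, attain its minimum, and satisfy $\E w<0$. Suppose $\G\subseteq\Omega^k$ is symmetric and measurable, and every $(k+1)$-tuple of negative total weight has a face in $\G$. Then $\sup_x d(x)\ge m_k$.
\end{proposition}

To pass from this to factors we use two standard tools. A \emph{fractional tiling} assigns non-negative weights to the copies of $S_k$ so that the total weight at each vertex is at most $1$. It is \emph{perfect} if equality holds at every vertex.

\begin{lemma}[Kahn~\cite{Kahn}]\label{kahn}
For all $k$ and $\xi>0$ there is $\zeta>0$ such that the following holds. If a fractional tiling has total weight $M$, and weight at most $\zeta$ on the copies through any given pair of vertices, then there are at least $(1-\xi)M$ disjoint copies of $S_k$.
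\end{lemma}

\begin{lemma}[Lo and Markstr\"om~\cite{LM}]\label{absorb}
For all $k$ and $\xi>0$ there is $\xi'>0$ such that the following holds for large $n$. Let $H$ be an $n$-vertex $k$-graph in which, for all vertices $u\ne v$, at least $\xi n^k$ $k$-sets form a simplex both with $u$ and with $v$. Then there is a set $U$, of size at most $\xi n$ and divisible by $k+1$, such that $H[U\cup W]$ has an $S_k$-factor whenever $W\subseteq V(H)\setminus U$ has size at most $\xi'n$ and divisible by $k+1$.
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem~\ref{main}]
Fix $k$ so large that Proposition~\ref{weighted} applies and $(2k+1)m_k<0.9$. This is possible because $km_k\to1/e$ by Theorem~\ref{turan}. Fix $\eps>0$.

We first show that, for large $s$, every $s$-vertex $k$-graph with $\delta_1\ge(1-m_k+\eps)\binom{s-1}{k-1}$ has a perfect fractional tiling. If not, Farkas' lemma gives a weighting $w$ of its vertex set $V$ that has negative sum but non-negative sum on every simplex. Let $\Omega=V\times[0,1]$, and let $\G$ consist of the tuples whose projection to $V^k$ is not an ordered edge. Then $d(x)\le m_k-\eps+O_k(1/s)$ for every $x$, contradicting Proposition~\ref{weighted}.

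Now let $H$ have $n$ vertices, where $n$ is large and divisible by $k+1$, and suppose $\delta_1(H)\ge(1-m_k+3\eps)\binom{n-1}{k-1}$. For any two vertices $u,v$, a random $k$-set fails to form a simplex with both with probability at most $(2k+1)m_k+o(1)$. Hence Lemma~\ref{absorb} applies with any sufficiently small $\xi$. We obtain an absorbing set $U$ such that $H'=H-U$ has normalised minimum degree at least $1-m_k+2\eps$. Write $n'=|V(H')|$.

Choose a large constant $s$. By Hoeffding's inequality, all but a proportion $\xi'/4$ of the $s$-sets of $H'$ induce normalised minimum degree at least $1-m_k+\eps$. Each of these $s$-sets has a perfect fractional tiling. Add these tilings and divide by $\binom{n'-1}{s-1}$. The result is a fractional tiling of $H'$ with total weight at least $(1-\xi'/4)n'/(k+1)$ and with weight at most $s/n'$ through each pair. By Lemma~\ref{kahn}, disjoint simplices cover all but at most $\xi'n$ vertices of $H'$. The set $U$ absorbs the remaining vertices.
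\end{proof}

\subsection{Stability and the exact value}
Feige's inequality says that if $w\ge-1$ and $\E w\le0$, then $k$ independent copies of $w$ have sum below $1$ with probability at least $1/e$. We need to know when this is nearly an equality.

\begin{theorem}[Stability]\label{stability}
Let $k\to\infty$ along a sequence. For each $k$, let $w$ be a bounded random variable on an atomless space with $w\ge-1$ and $\E w\le0$. Suppose that independent copies of $w$ satisfy
\[\Pp(w_1+\dots+w_k<1)\le 1/e+o(1).\]
Then, along a subsequence, there are numbers $h\to\infty$ such that $W=w/h$ satisfies, for every fixed $\kappa\in(0,1)$,
\[k\Pp(W\ge1-\kappa)\to1,\qquad k\E[W;W<1-\kappa]\to-1,\qquad k\E[W^2;W<1-\kappa]\to0.\]
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{weighted}]
Suppose that $m:=\sup d(x)<m_k$ for infinitely many $k$. All asymptotic notation refers to this sequence. Scale so that $\min w=w(x_0)=-1$. A random tuple $(x_0,x_1,\ldots,x_k)$ has a face in $\G$ with probability at most $(k+1)m$. By Theorem~\ref{turan} this is at most $1/e+o(1)$, so Theorem~\ref{stability} applies.

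Take $\kappa=1/100$, and let $B=\{W\ge1-\kappa\}$ and $A=\Omega\setminus B$. Define $\lambda$ and $u$ by
\[\Pp(B)=\frac{\lambda}{k+1},\qquad \E[W\mid A]=-\frac uk.\]
Then $\lambda\to1$ and $u\to1$. Let $d_A$ be the density of $\G$ in $A^k$, and let $d_B$ be its density in $A^{k-1}\times B$. Averaging $d(x)$ over $x\in A$ gives
\begin{equation}\label{avg}
m\ge \Pp(A)^{k-1}\Big(d_A+(k-1)\frac{\Pp(B)}{\Pp(A)}\,d_B\Big).
\end{equation}
We will show that any shortfall in $\Pp(A)$ or $d_A$ is repaid by $d_B$.

Sample $k$ independent points from $A$. Let $z_i$ be the value of $W+u/k$ at the $i$th point, let $z$ be a generic copy of $z_i$, and put $Z=\sum_i z_i$. We have $\E z=0$, $k\E z^2\to0$ and $-1/h\le z\le1-\kappa+o(1)$. Define $\nu\ge0$ by
\[k\,\E\min(z^2/\nu^2,\,|z|/\nu)=1.\]
If $z=0$ almost surely, take $\nu=0$; the error terms $o(\nu)$ below then vanish. Since $\nu^2\le k\E z^2$, we have $\nu\to0$. Put $\nu'=\max(\nu^{1/4},1/h)$, which also tends to $0$. The definition of $\nu$ gives
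\begin{equation}\label{orlicz}
k\E[z^2;|z|\le\nu]\le\nu^2,\qquad k\E[|z|;|z|>\nu]\le\nu.
\end{equation}
Consequently the truncation $z^\circ=z\one_{|z|\le\nu'}$ satisfies
\begin{equation}\label{trunc}
k\Pp(|z|>\nu')\le\nu^{3/4},\qquad k\E(z^\circ)^2\le2\nu\nu',\qquad -\nu\le k\E z^\circ\le0,\qquad z^\circ\le z.
\end{equation}
The last two assertions use $z\ge-\nu'$.

\begin{claim}\label{repair}
$d_A\ge(1-o(\nu))\tau_k$.
\end{claim}
\begin{proof}
Call a tuple of at most $k$ points of $A$ \emph{bad} if two of its points have $|z|>\nu'$, or if its values of $z^\circ$ sum to at least $\kappa/3$. By \eqref{trunc} and Chebyshev's inequality, a random tuple is bad with probability $O(\nu^{3/2}+\nu\nu')=o(\nu)$.

Split a $(k+1)$-tuple of points of $A$ into three consecutive blocks of nearly equal sizes $k_1,k_2,k_3$. If its weight is non-negative, then its values of $z$ sum to at least $u$. So either two of its points have $|z|>\nu'$, or its values of $z^\circ$ sum to at least $\kappa/2$. In either case some two of the blocks together form a bad tuple.

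Sample $N$ independent points from $A$, indexed by $[N]$. For $j=1,2,3$, take an independent random Tur\'an system $\mathcal T_j$ of uniformity $k_j-1$ on $[N]$. Define a $k$-graph on $[N]$ as follows. Include all $k$-sets whose points form a tuple in $\G$. Also include a $k$-set if, for some $j$, when it is split in increasing order into blocks of sizes $k_1,k_2,k_3$ with $k_j$ reduced by one, block $j$ lies in $\mathcal T_j$ and the other two blocks form a bad tuple.

By the previous paragraph and the hypothesis on $\G$, this is a Tur\'an system. Its expected density is at most $d_A+o(\nu)/k$, by \eqref{pik}. Let $N\to\infty$ and use $\tau_k\ge1/(k+1)$.
\end{proof}

Let $Y$ be the value of $W$ at a further independent random point of $B$. Put $D=u-\E Y$. The inequality $\E W\le0$ reads $\lambda\E Y\le u(k+1-\lambda)/k$, which rearranges to
\begin{equation}\label{mean}
1-\lambda\ge-\frac{\lambda D}{u(1+1/k)}=-(1+o(1))D.
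\end{equation}

\begin{claim}\label{gain}
For an absolute constant $c>0$, we have $8\kappa kd_B\ge c\nu+D-o(\nu)$.
\end{claim}
\begin{proof}
The total $W$-weight of our $k$ points of $A$ and our point of $B$ is $Q=Z+Y-u$. We first show that $\E|Q|\ge c\nu$. Jensen's inequality and symmetrisation give $\E|Q|\ge\E|Z|/2$. By the Marcinkiewicz--Zygmund inequality, it suffices to prove $\E(\sum z_i^2)^{1/2}=\Omega(\nu)$.

If $k\E[z^2;|z|\le\nu]\ge\nu^2/2$, this follows from the Paley--Zygmund inequality applied to $\sum z_i^2\one_{|z_i|\le\nu}$. Otherwise $k\E[|z|;|z|>\nu]\ge\nu/2$. Since $\Pp(|z|>\nu)\le1/k$, we then have $\E\max|z_i|\ge(\nu/2)(1-1/k)^{k-1}$. This proves the assertion, and therefore
\begin{equation}\label{Qlow}
\E Q_-=\tfrac12(\E|Q|+D)\ge\tfrac12(c\nu+D).
\end{equation}

For an upper bound, note that $Q_-\le Z_-+(u-Y)_+$ and $(u-Y)_+\le2\kappa$. Let $\mathcal E$ be the event that the $k$ points of $A$ form a tuple in $\G$. Conditionally on any one of these points, $\mathcal E$ has probability at most $m/\Pp(A)^{k-1}=O(1/k)$. We distinguish three events.
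\begin{itemize}
\item On $\{Z<-\kappa\}$ we have $Q_-\le3Z_-^2/\kappa$. By \eqref{trunc}, $\E Z_-^2\le\E(\sum z_i^\circ)^2=o(\nu)$.
\item On $\mathcal E$, split $Z$ into the terms with $|z_i|\le\nu$ and the others. By \eqref{orlicz} the first sum has $L^2$-norm $O(\nu)$, so by Cauchy--Schwarz it contributes $O(\nu/\sqrt k)$ to $\E[|Z|;\mathcal E]$. The second contributes $O(\nu/k)$, by conditioning on one point at a time. Also $\E[(u-Y)_+;\mathcal E]=d_A\E(u-Y)_+\le d_A\E Q_-$ by Jensen's inequality. Thus $\E[Q_-;\mathcal E]\le o(\nu)+O(1/k)\E Q_-$.
\item Outside these two events, $Q_-\le3\kappa$. Moreover, $Q<0$ forces one of the $k$ faces containing the point of $B$ to lie in $\G$, and this has probability at most $kd_B$.
\end{itemize}
Hence $\E Q_-\le4\kappa kd_B+o(\nu)$. Compare this with \eqref{Qlow}.
\end{proof}

We have $\Pp(A)=\frac{k}{k+1}\big(1+\frac{1-\lambda}k\big)$ and $k\tau_k\to1$. So \eqref{avg}, Claim~\ref{repair} and Bernoulli's inequality give
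\[\frac m{m_k}\ge1+\frac{k-1}k(1-\lambda)+\frac{kd_B}2-o(\nu).\]
If $D<-c\nu/2$, then by \eqref{mean} the right side is at least $1+c\nu/4-o(\nu)$. If $D\ge-c\nu/2$, then by \eqref{mean} and Claim~\ref{gain} it is at least
\[1-2D_++6(c\nu+D)-o(\nu)\ge1+3c\nu-o(\nu).\]
In both cases $m\ge m_k$ for large $k$, a contradiction.
\end{proof}

\section{The existence and covering thresholds for $S_k$}\label{exist}
\subsection{Labellings}
An \emph{$(r,m,\eta)$-labelling} is a random map $h$ from the $r$-subsets of $\mathbb N$ to a set of $m$ labels such that, for every $(r+1)$-set $X$,
\[\E\,|\{h(X-x):x\in X\}|\ge(1-\eta)(r+1).\]
Call $(c,\eta)$ \emph{attainable} if an $(r,\lfloor r/c\rfloor,\eta)$-labelling exists for all large $r$. Independent uniform labels show that $(\theta,\theta)$ is attainable for every $\theta\in(0,1)$.

\begin{lemma}\label{step}
For every $\theta\in(0,1/10)$ there is $\eps\in(0,\theta)$ with the following property. If $c\le1-\theta$ and $(c,\eta)$ is attainable, then so is $((1+\eps)c,\eta+10\theta\eps)$.
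\end{lemma}

We will add up labellings of several classes, using a checksum of the class sizes as in~\cite{FR} to tell the classes apart. We then abolish a proportion $\eps$ of the labels. A set that loses its label chooses a new one that is vacant in most of its one-vertex extensions. To make this choice possible, each sum ignores a few classes.

\begin{proof}
Put $M=\theta^{-3}+1$, $K=10(\theta/2)^{-M-4}$ and $\eps=\theta/K$. Fix an integer $s\ge\theta^{-3}/\eps$. Let $r\to\infty$, and set
\[n=\frac{r+1}s,\qquad m=\Big\lceil\frac{n+n^{2/3}}c\Big\rceil,\qquad q=\lceil cm\rceil.\]
Thus $1-q/m\ge\theta/2$. Fix $R\subseteq\Z_m$ of size $\lceil\eps m\rceil$. Our labels will be the elements of $\Z_s\times(\Z_m\setminus R)$, and there are at most $r/((1+\eps)c)$ of them. All random ingredients below are independent.

\smallskip\noindent\textbf{Classes.}
Assign each element of $\mathbb N$ to a uniformly random class $d\in\Z_s$. For a finite set $Y$, let $Y_d$ be its part in class $d$. Its \emph{profile} is $y=(|Y_d|)_d$, a point of the lattice $L=\Z^{\Z_s}$ with standard basis $(e_d)$. Put $\sigma(y)=\sum_d dy_d\in\Z_s$.

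For $n/2\le j\le n+n^{2/3}$, take a $(j,m,\eta)$-labelling $h_j$ with values in $\Z_m$. For each $d$ and $j$, take a uniform permutation $\pi_{d,j}$ of $\Z_m$. Write $g_d(S)=\pi_{d,|S|}(h_{|S|}(S))$.

\smallskip\noindent\textbf{Targets.}
Give each $p\in L$ an exponential variable $E_p$ of mean $1$ and a uniform \emph{tag} in $\Z_s$. For $y\in L$ and $T\subseteq\Z_s$, put
\[t(y,T)=\frac{E_{y+\one_T}}{\theta^{|T|}(1-\theta)^{s-|T|}}.\]
Let $T(y)$ be the set $T$ minimising $t(y,T)$, and let $\rho(y)$ be the tag of $y+\one_{T(y)}$. (This is the usual exponential-clock form of correlated sampling.) The set $T(y)$ contains each class with probability $\theta$, and the minimum value is exponential with mean $1$.

Let $\Lambda(y)$ be the set of tags of the points $y+\one_T$ with $t(y,T)\le\theta^{-2}$. The expected number of such $T$ is at most $\theta^{-2}$. Define the set of \emph{ignored} classes by
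\[B(y)=\{b:\sigma(y)\in\Lambda(y-e_b)\}.\]
For fixed $b$ and $y$, we have $\Pp(b\in B(y))\le\theta^{-2}/s\le\theta\eps$.

\smallskip\noindent\textbf{The new labelling.}
Let $Y$ be an $r$-set with profile $y$. If some $y_d$ lies outside $[n-2n^{2/3},n+n^{2/3}]$, label $Y$ arbitrarily. Otherwise put
\[f(Y)=\sum_{d\notin B(y)}g_d(Y_d).\]
If $f(Y)\notin R$, give $Y$ the label $(\sigma(y),f(Y))$. If $f(Y)\in R$, define for each $d\in\Z_s$
\[d^*=d+\rho(y)-\sigma(y),\qquad y^d=y+e_{d^*}-e_d,\qquad \alpha_d=\sum_{b\notin B(y^d)\cup\{d,d^*\}}g_b(Y_b).\]
Note that $\sigma(y^d)=\rho(y)$. Extend $\{h_{y_d-1}(Y_d-x):x\in Y_d\}$ to a $q$-subset of $\Z_m$ by a fixed rule, and let $Q_d$ be its image under $\pi_{d,y_d-1}$. Put
\[\D(y)=\{d:d^*\notin T(y)\},\qquad C(Y)=\Z_m\setminus\Big(R\cup\bigcup_{d\in\D(y)}(Q_d+\alpha_d)\Big).\]
Give $Y$ the label $(\rho(y),\ell)$, with $\ell$ chosen uniformly from $C(Y)$. If $C(Y)$ is empty, label $Y$ arbitrarily.

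\smallskip\noindent\textbf{Analysis.}
Fix an $(r+1)$-set $X$, with profile $v$. With probability $1-o(1)$ all $v_a$ are within $n^{2/3}$ of $n$, and we assume this. For each $a$, choose a largest $I_a\subseteq X_a$ on which $z\mapsto h_{v_a-1}(X_a-z)$ is injective. Then $\E\sum_a|I_a|\ge(1-\eta)(r+1)$. From now on we condition on the classes and on the maps $h_j$, and we consider only elements of the sets $I_a$. The \emph{label of $z$} means that of $X-z$.

Call class $a$ \emph{sound} if $a\notin B(v-e_a)$. This fails with probability at most $\theta\eps$. If $a$ is sound and $z\in I_a$, then $f(X-z)$ equals $g_a(X_a-z)$ plus a term independent of $z$. Call $z$ \emph{moved} if $f(X-z)\in R$. Given everything except the permutations, this has probability $\eps+o(1)$. The values $\sigma(v-e_a)$ are distinct, so the unmoved elements of the sound classes have distinct labels.

For a class $a$, write $y=v-e_a$ and $d_0=\sigma(v)-\rho(y)$. Then $d_0^*=a$ and $y^{d_0}=v-e_{d_0}$. Call $a$ \emph{safe} if
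\begin{enumerate}[(i)]
\item $d_0\ne a$, neither $a$ nor $d_0$ is in $T(y)$, and $t(y,T(y))\le1/\theta$;
\item at most $M$ classes $d\in\D(y)$ satisfy $a\in B(y^d)\cup\{d^*\}$.
\end{enumerate}
Since $d_0$ is uniform and independent of $T(y)$, condition (i) fails with probability at most $1/s+2\theta+e^{-1/\theta}\le4\theta$.

For (ii), condition on $T(y)$, on $t(y,T(y))$ and on $\rho(y)\ne\sigma(y)$. Let $d\in\D(y)$ with $d^*\ne a$. Comparing $d^*$-coordinates shows that $y+\one_{T(y)}$ is not of the form $y^d-e_a+\one_T$. The conditioning makes all other $E_p$ stochastically larger and leaves their tags uniform. Hence $\Pp(a\in B(y^d))\le\theta^{-2}/s$. By Markov's inequality (ii) fails with conditional probability at most $\theta$. So $a$ is safe with probability at least $1-5\theta$.

If $a$ is safe, then $t(y-e_{d_0},T(y)\cup\{d_0\})=\frac{1-\theta}\theta t(y,T(y))\le\theta^{-2}$. So $\rho(y)\in\Lambda(y-e_{d_0})$, which says that $a\in B(v-e_{d_0})$. Let $z\in I_a$ be moved, and put $Y=X-z$. An unmoved element $x$ whose label begins with $\rho(y)$ lies in class $d_0$. If that class is sound, then $f(X-x)\in Q_{d_0}+\alpha_{d_0}$, because class $a$ is ignored in $f(X-x)$. Also $d_0\in\D(y)$. So, provided $C(Y)\neq\emptyset$, the label of $z$ differs from the labels of all unmoved elements of sound classes.

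It remains to count collisions between moved elements. The sets $Q_d$ are independent uniform $q$-sets, and they are independent of $f(Y)$ and of the $\alpha_d$. Thus, given the other ingredients, $|C(Y)|$ has mean
\[\mu(y)=(m-|R|)(1-q/m)^{|\D(y)|}\]
and variance at most $\mu(y)$. Call $z$ \emph{wide} if $|C(X-z)|\ge\mu(y)/2$. This fails with probability $o(1)$.

Take distinct $z\in I_a$ and $z'\in I_{a'}$, and use primes for the objects attached to $z'$. Condition on the variables $E_p$ and the tags, and suppose that both classes are sound and safe and that $\rho(y)=\rho(y')$. Condition also on all the permutations $\pi_{b,v_b}$. Put $\xi=g_a(X_a-z)$ and $\xi'=g_{a'}(X_{a'}-z')$. These values are independent and uniform if $a\ne a'$, and they form a uniform pair of distinct values if $a=a'$. So both elements are moved with probability $\eps^2+o(1)$.

Consider $d\in(\D(y)\cap\D(y'))\setminus\{a,a'\}$ that is not one of the at most $M$ exceptions in (ii) for $a$. If $a=a'$, then $\alpha_d-\alpha'_d=\xi-\xi'\ne0$. If $a\ne a'$, then $\alpha_d$ is $\xi$ plus a constant, while $\alpha'_d$ does not involve $\xi$. So, outside an event of probability at most $s/m$, all these $d$ have $\alpha_d\ne\alpha'_d$.

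For $d\notin\{a,a'\}$ we have $Q_d=Q'_d$, and these sets are still independent and uniform. Two distinct given points both avoid $Q_d$ with probability at most $(1-q/m)^2$. Outside the exceptional event, the conditional mean of $|C(X-z)\cap C(X-z')|$ is therefore at most
\[m(1-q/m)^{|\D(y)|+|\D(y')|-M-4}.\]
Dividing by $\mu(y)\mu(y')/4$, we see that $z$ and $z'$ are both moved, both wide and equally labelled with probability at most $K\eps^2/m$. The exceptional event contributes only $O(m^{-2})$ to this.

If $a\ne a'$ and $a\notin T(y)$, then $y+\one_{T(y)}$ and $y'+\one_{T(y')}$ differ in coordinate $a$. So the probability that $a$ is safe and $\rho(y)=\rho(y')$ is at most $1/s$. The expected number of pairs $z,z'$ to which our estimate applies is thus at most $(1+o(1))sn^2$. As $n\le m$, the expected number of collisions among them is at most $2K\eps^2(r+1)=2\theta\eps(r+1)$.

Discard the elements of unsound classes, the moved elements that are not wide or lie in unsafe classes, and one element from each remaining collision. The surviving elements have distinct labels. The expected number discarded is at most $(\theta\eps+5\theta\eps+2\theta\eps+o(1))(r+1)$, which proves the lemma.
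\end{proof}

\subsection{Tur\'an systems and coverings}
\begin{proof}[Proof of Theorem~\ref{turan}]
Start from $(\theta,\theta)$ and apply Lemma~\ref{step} until $c>1-\theta$. This takes $O(\eps^{-1}\log(1/\theta))$ steps, so the final error is $O(\theta\log(1/\theta))$. Hence, for every $\eta>0$ and all large $r$, there is an $(r,m,\eta)$-labelling with $r\le m\le(1+\eta)r$. Choose a uniform label, and let $\mathcal S$ be the family of $r$-sets that carry it. Each $r$-set lies in $\mathcal S$ with probability at most $1/r$. Each $(r+1)$-set has no face in $\mathcal S$ with probability at most $2\eta$.

We finish with one step of Pikhurko's recursion~\cite{Pik}. Put $r=\lfloor(1-\sqrt\eta)k\rfloor$, and let $\mathcal T$ be an independent random Tur\'an system of uniformity $k-r-1$ on $[N]$. Select a $k$-subset of $[N]$ if its first $r$ elements form a member of $\mathcal S$. Select it also if its first $r+1$ elements have no face in $\mathcal S$ and the other elements form a member of $\mathcal T$. The selected sets form a Tur\'an system. By \eqref{pik},
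\[\tau_k\le\frac1r+2\eta\,\tau_{k-r-1}\le\frac{1+O(\sqrt\eta)}k\]
for large $k$. Together with $\tau_k\ge1/(k+1)$, this gives $k\tau_k\to1$.

The lower bound on $c_1$ comes from extremal $S_k$-free $k$-graphs. For the upper bound, suppose the normalised minimum degree is at least $1-\delta$, where $\delta<1/(k+1)$ is fixed. A random $k$-set fails to form a simplex with a given vertex with probability at most $(k+1)\delta+o(1)<1$.
\end{proof}

\section{Concluding remarks}\label{end}
Theorem~\ref{main} does not reach the tetrahedron, and our compactness argument gives no explicit value of $k_0$. Several questions remain.
\begin{enumerate}[1.]
\item Does the formula of Theorem~\ref{main} hold for every $k\ge2$? For $k=3$, together with Tur\'an's conjecture $\pi(S_3)=5/9$, it would give the threshold $3/4$.
\item For fixed $j\ge2$ and large $k$, is the tiling threshold of the complete $k$-graph $K$ on $t=k+j$ vertices equal to $1-(1-1/t)^{k-1}(1-\pi(K))$?
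\item Is the codegree density of $S_k$ also $1-(1+o(1))/k$? The ignored classes in Lemma~\ref{step} create $(k-1)$-sets of large degree, so our construction does not answer this.
\end{enumerate}

\section{Appendix: proof of Theorem~\ref{stability}}
We use the following theorem, which was conjectured by Gaffke.

\begin{theorem}[Vlassis and Thomas~\cite{VT}]\label{vt}
For $x\in[0,\infty)^k$, let $K(x)=\Pp\big(\sum_{i=1}^kx_iE_i\le\sum_{i=0}^kE_i\big)$. If $X_1,\ldots,X_k$ are independent and non-negative with means at most $1$, then $\Pp(K(X)\le\alpha)\le\alpha$ for every $\alpha\in[0,1]$.
\end{theorem}

We apply it to $q=1-K$, in the form $\Pp(q(X)<\alpha)\ge\alpha$. We also need a stable form of Gr\"unbaum's inequality for sums of exponentials.

\begin{lemma}\label{exp}
There is an absolute constant $C\ge1$ with the following property. Let $Z=b+\sum_ia_iE_i$ be a finite sum with $\Pp(Z>0)=e^{-u}$, where $0<u<\infty$. Then there are $\sigma>0$ and $\gamma\ge0$ such that
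\begin{enumerate}[(i)]
\item $1-u=\E Z/\sigma+\gamma$;
\item if $\gamma\le1/C$, then $a=\max a_i$ satisfies $|a-\sigma|\le C\gamma\sigma$, and the squares of the other $a_i$ sum to at most $C\gamma\sigma^2$;
\item if all $a_i\ge0$, then $\sigma u\le-b$.
\end{enumerate}
\end{lemma}
\begin{proof}
The law of $Z$ is log-concave, so $x\mapsto-\log\Pp(Z>x)$ is convex. Its inverse $\psi$ on $(0,\infty)$ is concave and increasing, and $\psi(u)=0$. Moreover $Z$ has the law of $\psi(E)$, where $E$ is exponential with mean $1$. Let $\sigma(x-u)$ be a supporting line of $\psi$ at $u$. In law,
\[Z/\sigma=E-u-\Delta,\qquad\text{where }\Delta\ge0.\]
Putting $\gamma=\E\Delta$ gives (i). Letting $x\to0$ in $\psi(x)\le\sigma(x-u)$ gives (iii).

Suppose $\gamma$ is small, and put $b_i=a_i^2/\sigma^2$. Comparing the moduli of characteristic functions at $t=1,2$ gives $\prod_i(1+b_it^2)=1+t^2+O(\gamma)$. Let $s_j$ be the $j$th elementary symmetric function of the $b_i$. Subtracting four times the equation for $t=1$ from that for $t=2$ gives $\sum_{j\ge2}(4^j-4)s_j=O(\gamma)$. Therefore $s_2=O(\gamma)$ and $s_1=1+O(\gamma)$. Since $\max b_i\ge(s_1^2-2s_2)/s_1$, one $b_i$ is $1+O(\gamma)$ and the others sum to $O(\gamma)$.

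If the corresponding $a_i$ were negative, then $\Pp(Z-\E Z<-2\sigma)$ would tend to $e^{-3}$ as $\gamma\to0$. But this probability is at most $\Pp(\Delta>1)\le\gamma$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stability}]
\textbf{Step 1: finding the scale.}
Fix $\lambda=1/(4C)$. Choose $h$ and an event $A_0$ of probability $1-\lambda/k$ such that $w\le h$ on $A_0$ and $w\ge h$ outside $A_0$. Condition all $k$ samples on $A_0$. Under this conditioning,
\begin{equation}\label{cond}
\Pp\Big(\sum w_i<1\Big)\le e^{-1+\lambda}+o(1).
\end{equation}
In particular $h>0$. The variables $w_i'=w_i+\lambda h/k$ are at least $-1$ and have mean at most $0$. They are at most $h'=h(1+\lambda/k)$. Put $\lambda'=\lambda h/h'$, which tends to $\lambda$.

For fixed sample values let $Z=\sum w'_iE_i-E_0$. Then $\Pp(Z>0)$ is the value of $q$ at $(1+w_i')_i$. If $\sum w_i\ge1$, then $\E Z\ge\lambda h$, and we may apply Lemma~\ref{exp}. Since $a\le h'$, we can write $\E Z/a=\lambda'+D$ with $D\ge0$. If $\gamma>1/(2C)$, then $1-u>2\lambda$. Otherwise
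\[1-u\ge(\lambda'+D)(1-C\gamma)+\gamma\ge\lambda'+D/2+\gamma/2.\]

Fix a small $\theta\in(0,\lambda)$. By Theorem~\ref{vt} and \eqref{cond}, with probability at least $\theta/4$ we have both $\sum w_i\ge1$ and $q<e^{-1+\lambda'+\theta}$. On this event $1-u<\lambda'+\theta$, so $D,\gamma\le2\theta$. It follows that $a=(1+O(\theta))h$ and $\E Z=(\lambda+O(\theta))h$. The squares of the other coefficients, one of which is $-1$, sum to $O(\theta)h^2$. In particular $1/h=O(\sqrt\theta)$.

Now remove the conditioning, and let $\theta\to0$ sufficiently slowly. Put $W=w/h$. We have $h\to\infty$, and for some $\rho=O(\sqrt\theta)$ with $\rho\ge1/h$ the following event has probability at least $\theta/8$: one $W_i$ equals $1+O(\theta)$, while the others have sum $-1+O(\rho)$ and sum of squares at most $\rho^2$.

\smallskip\noindent\textbf{Step 2: the small values.}
Put $W^\circ=W\one_{|W|\le\rho}$ and $J=W-W^\circ$. Then $J\ge0$, because $W\ge-\rho$. Let $v=k\E(W^\circ)^2$. Since $e^{-x}\le1-x/2$ on $[0,1]$,
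\[\frac\theta8\le\Pp\Big(\sum(W_i^\circ)^2\le\rho^2\Big)\le e\,\E\exp\Big(-\sum(W_i^\circ)^2/\rho^2\Big)\le\exp\Big(1-\frac v{2\rho^2}\Big).\]
So $v=O(\theta\log(1/\theta))\to0$. By Bernstein's inequality, the probability that $\sum W_i^\circ$ deviates from its mean by any fixed amount is $o(\theta)$. The event from Step~1 therefore forces $k\E W^\circ\to-1$. Hence $\sum W_i^\circ\to-1$ in probability, and
\begin{equation}\label{J}
k\E J\le1+o(1),\qquad k\Pp(J\ge1)\ge\lambda,\qquad \Pp\Big(\sum J_i<1-\delta\Big)\le\frac1e+o(1)
\end{equation}
for every fixed $\delta>0$.

\smallskip\noindent\textbf{Step 3: the large values.}
Pass to a subsequence on which the measures $ky\,\Pp(J\in dy)$ converge weakly on $[0,\infty]$ to a measure $\omega$. It has total mass at most $1$, and $\omega([1,\infty])\ge\lambda$. We claim that $\mu:=\omega([0,1))$ is zero.

Suppose not. Take a small $\beta>0$ with $\omega(\{1-\beta\})=0$, and put $\mu_\beta=\omega([0,1-\beta))$ and $\zeta=\mu-\mu_\beta$. We have $\zeta\to0$ as $\beta\to0$, so we may assume $\mu/2\le\mu_\beta\le1-\lambda$. Also
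\begin{equation}\label{intensity}
\lim k\Pp(J\ge1-\beta)\le1-\mu+\frac\zeta{1-\beta}\le1-\mu_\beta+2\beta\zeta.
\end{equation}
Condition all samples on $J_i<1-\beta$. Their common mean is then $\bar J=(\mu_\beta+o(1))/k$. Fix a small $\delta>0$. For fixed sample values, let $Z=\sum J_iE_i-(\mu_\beta+\delta)$. By the law of large numbers for $\sum_{i=0}^kE_i$, the value of $q$ at $(J_i/\bar J)_i$ is at least $\Pp(Z>0)-o(1)$, uniformly in the sample.

Suppose $\sum J_i\ge1-\delta$, so that $\E Z\ge1-\mu_\beta-2\delta>0$. Apply Lemma~\ref{exp}. If $\gamma\ge\beta/(2C)$, then (i) and (iii) give
\[u\le\frac{(\mu_\beta+\delta)(1-\gamma)}{1-\delta}\le\mu_\beta-\frac{\mu\beta}{4C}+O(\delta).\]
If $\gamma<\beta/(2C)$, then (ii) gives $\sigma\le(1-\beta)/(1-\beta/2)\le1-\beta/2$, and (i) gives
\[u\le1-(1+\beta/2)\E Z\le\mu_\beta-\frac{\lambda\beta}2+O(\delta).\]
Let $c=\min(\mu/(8C),\lambda/4)$, and choose $\delta$ sufficiently small in terms of $\beta$ and $c$. In both cases $u\le\mu_\beta-c\beta$. Thus $\sum J_i\ge1-\delta$ implies $q\ge e^{-\mu_\beta+c\beta}-o(1)$.

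By Theorem~\ref{vt}, the conditional probability that $\sum J_i<1-\delta$ is at least $e^{-\mu_\beta+c\beta}-o(1)$. Removing the conditioning by means of \eqref{intensity}, we obtain
\[\Pp\Big(\sum J_i<1-\delta\Big)\ge e^{-1+c\beta-2\beta\zeta}-o(1).\]
For $\beta$ so small that $2\zeta<c$, this contradicts \eqref{J}. Hence $\mu=0$.

Finally fix $\kappa\in(0,1)$. We have shown that $k\E[J;J<1-\kappa]\to0$. Together with Step~2, this gives the last two conclusions of the theorem. Moreover $k\Pp(W\ge1-\kappa)$ converges to $\ell=\int y^{-1}\,d\omega\le1$. With probability $e^{-\ell}-o(1)$, no $J_i$ reaches $1-\kappa$ and $\sum J_i<1/2$. So \eqref{J} gives $\ell\ge1$, which proves the first conclusion.
\end{proof}

\end{document}
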